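\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bnd}{\mathbf{bnd}}
\newcommand{\Lim}{\mathbf{lim}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\title{The Poisson boundary of metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We identify the Poisson boundary of every centered, finitely supported random walk on a finitely generated metabelian group with torsion commutator subgroup. This covers the simple random walks on Baumslag's finitely presented groups, where it can happen that no linear coordinate of the walk stabilizes. A boundary point is the sum of a random series, taken in a completion along the trace of the abelianized walk. The description also holds for all other finitely generated metabelian groups, unless the commutator subgroup has an associated prime of characteristic zero and transcendence degree two.
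\end{abstract}
\maketitle

\section{Introduction}

This paper is about random walks on finitely generated metabelian groups. The best understood examples are the lamplighter groups $\F_p\wr\Z^d$. Our guiding examples are the \emph{Baumslag groups}
\[
\mathsf B_d(p)\coloneqq \F_p\big[X_i^{\pm1},(1+X_i)^{-1}:1\le i\le d\big]\rtimes\Z^{2d},
\]
where $x=(a_1,b_1,\dots,a_d,b_d)$ acts as multiplication by $\lambda(x)\coloneqq\prod_iX_i^{a_i}(1+X_i)^{b_i}$. These groups are finitely presented \cite{Bau73}, and for $d\ge3$ their simple random walks have a non-trivial Poisson boundary \cite{Ers04,EF}. We call a probability measure on a group $G$ \emph{centered} if its support is a finite generating set and its image in $G^{\mathrm{ab}}\otimes\R$ has mean zero. Every simple random walk is centered.

Kaimanovich and Vershik \cite{KV83} conjectured that the Poisson boundary of a lamplighter group over $\Z^d$, $d\ge3$, is the space of limit lamp configurations. This was proved by Erschler \cite{Ers11} for $d\ge5$ and by Lyons and Peres \cite{LP21} for $d\ge3$, together with its analogue for free metabelian groups. Frisch and Silva \cite{FS} treated general wreath products and free solvable groups. There are similar results for discrete affine groups of trees \cite{BTZ21}, and for walks with drift on the lampshuffler group over $\Z$ \cite{Sil}. In all these cases a group element has coordinates which stabilize along the walk, and the boundary consists of their limits. For affine and triangular groups over number fields one uses convergence in local fields instead \cite{Kai91,Bro06,Sch09}, but there centered walks have a trivial boundary.

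Erschler and Frisch \cite{EF} determined which linear groups of positive characteristic have a non-trivial boundary for simple random walks. In the metabelian case these are the groups of Krull dimension at least $3$. Their proof estimates entropy and does not describe the boundary. The difficulty is visible in $\mathsf B_d(p)$. This group is the quotient of $\F_p\wr\Z^{2d}$ by the subgroup of \emph{relations}, that is, of finitely supported configurations $\psi$ with $\sum_x\psi(x)\lambda(x)=0$. The identities
\[
1=(1+X_1)^{p^k}-X_1^{p^k},\qquad k\ge0,
\]
trade one lamp for two lamps that are arbitrarily far away. Hence every configuration is a pointwise limit of relations. In fact, for large $p$, no non-zero linear functional stabilizes along the standard walk on $\mathsf B_3(p)$ (Proposition \ref{prop:nolamps}).

We show that the boundary is obtained by allowing only the relations that stay near the path. Say that two subsets of $\Z^D$ are \emph{parallel} if there exist $\theta<1$ and $C>0$ such that every point $x$ of either set is within distance $C(1+|x|)^\theta$ of the other set. This is an equivalence relation, and we call the class of an infinite set a \emph{track}.

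\begin{thm}\label{thm:baumslag}
Let $d\ge3$. Consider a centered random walk on $\F_p\wr\Z^{2d}$ and its image in $\mathsf B_d(p)$. The following holds on a set of trajectories of full measure. Two trajectories with limit lamp configurations $\varphi$ and $\varphi'$ define the same point of the Poisson boundary of $\mathsf B_d(p)$ if and only if
\begin{enumerate}
\item $\supp\varphi$ and $\supp\varphi'$ are parallel, and
\item for some set $U$ parallel to them, $\varphi-\varphi'$ is a pointwise limit of relations supported in $U$.
\end{enumerate}
\end{thm}

To our knowledge, this is the first identification of a non-trivial Poisson boundary of a simple random walk on a finitely presented amenable group.

Now let $G$ be any finitely generated metabelian group, and let $Q=G^{\mathrm{ab}}$. The $\Z[Q]$-module $[G,G]$ has finitely many associated primes $\p$. The \emph{characteristic} of $\p$ is that of the fraction field of $\Z[Q]/\p$, and its \emph{degree} $d_\p$ is the transcendence degree of this field over its prime field. Each $\p$ with $d_\p\ge3$ gives a homomorphism $G\to M\rtimes Q$, where $M$ is spanned by the translates of a module of finite length under a lattice $\Lambda\cong\Z^D$. Each track $\cT$ in $\Lambda$ defines a completion $\widehat M_\cT$, in which the translates that go to infinity along $\cT$ tend to zero. We put
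\[
\partial_\p G\coloneqq\big\{(\cT,\xi):\cT\text{ is a track in }\Lambda,\ \xi\in\widehat M_\cT\big\}.
\]
The precise definitions are in Section \ref{sec:algebra}. The $G$-space $\partial_\p G$ does not depend on the measure. The $M$-coordinate of the walk is a partial sum of a series, which converges in the completion along the track of the projected walk. So almost every trajectory has a limit in $\partial_\p G$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\mu$ be a centered measure on a finitely generated metabelian group $G$. Suppose that $[G,G]$ is a torsion group or, more generally, that it has no associated prime of characteristic $0$ and degree $2$. Then the Poisson boundary of $(G,\mu)$ is
\[
\prod_{\p\,:\,d_\p\ge3}\partial_\p G,
\]
endowed with the hitting measure. More precisely, on a set of full measure, two trajectories define the same point of the Poisson boundary if and only if they have the same limit in this product.
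\end{thm}

The excluded primes are those of the case left open in \cite{EF}. They occur in the two-dimensional torsion-free Baumslag group, whose boundary is non-trivial by \cite{EFR}. Our method does not apply to them.

The main point of the proof is that the group element remembers the path. Two typical trajectories that meet in $G$ at a late time must have stayed close in $\Lambda$ at all earlier scales (Proposition \ref{prop:rigidity}). We prove this with a finite family of valuations, provided by a theorem of Bieri and Groves \cite{BG84}.

Several ingredients come from earlier work. Counting the dimension of a space by its valuations is the basic device of the theory of Newton--Okounkov bodies \cite{KK12}. Our uses of transience in Lemma \ref{lem:exposure} and of exchanged increments in Lemma \ref{lem:switch} are inspired by the lower bounds on entropy in \cite{Ers04,EF}. Estimating conditional entropy by revealing a coarse trajectory follows \cite{CFFT,FS}.

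\subsection{Organization}
Section \ref{sec:algebra} constructs the completions and the valuations. Section \ref{sec:background} recalls facts about random walks. In Section \ref{sec:walks} we study the submodules spanned by neighborhoods of a random path. Theorems \ref{thm:main} and \ref{thm:baumslag} are proved in Section \ref{sec:proof}. Section \ref{sec:nolamps} shows that Baumslag groups need not have stabilizing coordinates.

\section{Metabelian groups and their completions}\label{sec:algebra}

\subsection{Primary quotients}\label{sub:primary}
Let $Q$ be a finitely generated abelian group and $\p$ a prime ideal of $\Z[Q]$. Let $K$ be the fraction field of $\Z[Q]/\p$, let $K_0$ be its prime field, let $d$ be its transcendence degree, and let $\lambda:Q\to K^\times$ be the natural map.

\begin{defn}
A \emph{primary group of degree $d$} is a finitely generated non-abelian subgroup of $E\rtimes Q$ that surjects onto $Q$, where $E$ is a module of finite length over the local ring $\Z[Q]_\p$.
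\end{defn}

For example, $\mathsf B_d(p)$ is primary of degree $d$, with $E=K=\F_p(X_1,\dots,X_d)$.

Let $G$ be finitely generated metabelian and $Q=G^{\mathrm{ab}}$. Then $[G,G]$ is a finitely generated $\Z[Q]$-module. Fix a reduced primary decomposition $0=\bigcap_\p N_\p$ in it, and put $G_\p=G/N_\p$. Thus $G$ embeds in $\prod_\p G_\p$.

\begin{lem}\label{lem:primary}
Each $G_\p$ is either nilpotent, with $d_\p=0$, or primary of degree $d_\p$.
\end{lem}
\begin{proof}
A power of $\p$ annihilates $[G_\p,G_\p]\ne0$, and this module embeds in its localization $E$ at $\p$, which has finite length. If $\lambda$ is trivial, then $\p$ contains the augmentation ideal and $G_\p$ is nilpotent. Otherwise choose $g_0\in G_\p$ whose image $q_0\in Q$ satisfies $\lambda(q_0)\ne1$. Pushing out gives an extension $1\to E\to\widetilde G\to Q\to1$ that contains $G_\p$. Since $q_0-1$ is invertible on $E$, each coset of $E$ contains exactly one element that commutes with $g_0$. So the centralizer of $g_0$ is a complement to $E$.
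\end{proof}

For the rest of this section, $G\leqslant E\rtimes Q$ is primary of degree $d$. Put $\Bbbk=\mathbb Q$ in characteristic $0$. In characteristic $p$, put $\Bbbk=\Z/p^s\Z$, where $p^sE=0$. \emph{Submodule} will mean $\Bbbk$-submodule, and $\dim$ will denote length over $\Bbbk$.

Let $Q_0$ be the group of $q\in Q$ such that $\lambda(q)$ is algebraic over $K_0$. Then $\Lambda\coloneqq Q/Q_0$ is isomorphic to $\Z^D$, with $D\ge d$. Fix a splitting $Q=Q_0\times\Lambda$, and write $B(x,r)$ for balls of the supremum norm on $\Lambda$. Let $M_0\subseteq E$ be the $\Bbbk[Q_0]$-module generated by the first coordinates of a finite generating set of $G$. Every element of $Q_0$ satisfies a monic polynomial over $\Bbbk$ on $E$, so $\dim M_0<\infty$. For $A\subseteq\Lambda$ define
\[
V(A)\coloneqq\sum_{x\in A}x\cdot M_0,\qquad M\coloneqq V(\Lambda).
\]
Then $G\leqslant M\rtimes Q$, and $qV(A)=V(A+\bar q)$, where $\bar q\in\Lambda$ is the image of $q$.

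\subsection{Completions along tracks}
A track is stable under finite unions and under translations, so the following definition makes sense.

\begin{defn}
The \emph{completion of $M$ along a track $\cT$} is
\[
\widehat M_\cT\coloneqq\varinjlim_{U\in\cT}\ \varprojlim_{R\to\infty}\ M/V\big(U\setminus B(0,R)\big).
\]
We put $\partial G\coloneqq\{(\cT,\xi):\xi\in\widehat M_\cT\}$, with the action $(m,q)(\cT,\xi)=(\cT,m+q\xi)$. For a general metabelian group, $\partial_\p G\coloneqq\partial G_\p$.
\end{defn}

Another choice of $M_0$ gives the same completions, since each choice is contained in finitely many translates of the other. For a lamplighter group, $\widehat M_\cT$ is the group of configurations supported in some member of $\cT$.

\subsection{Valuations}
From now on $c$ and $C$ denote positive constants, which may depend on the group and the measure and may change from line to line. Let $l$ be the length of $E$ over $\Z[Q]_\p$. Order $\Gamma=\{1,\dots,l\}\times\R$ lexicographically, and let $\R$ act on $\Gamma$ by translating the second coordinate.

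\begin{prop}\label{prop:val}
For $r\ge1$ we have
\begin{enumerate}
\item[(V1)] $\dim V(B(0,r))\le Cr^d$.
\end{enumerate}
If $d\ge1$, there are finitely many maps $v_i=(e,\nu_i):M\setminus\{0\}\to\Gamma$, with a common first coordinate $e$, and homomorphisms $\chi_i:\Lambda\to\R$ with images of rank $d$, such that:
\begin{enumerate}
\item[(V2)] with $v_i(0)=\infty$, the sets $\{v_i\ge z\}$ and $\{v_i>z\}$ are submodules for every $z\in\Gamma$, and their quotient has dimension at most $C$;
\item[(V3)] $v_i(qm)=v_i(m)+\chi_i(\bar q)$ for $q\in Q$;
\item[(V4)] $|\nu_i(m)-\chi_i(x)|\le Cr$ for $r\ge1$ and $0\ne m\in V(B(x,r))$;
\item[(V5)] $\max_i\chi_i(x)\ge c|x|$ for $x\in\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Delta\subseteq\mathrm{Hom}(\Lambda,\R)$ be the set of characters $\nu\circ\lambda$, where $\nu$ is a real valuation of $K$ that is trivial on $K_0$. By \cite[Theorem A]{BG84}, $\Delta$ is a finite union of rational polyhedra, each of dimension $d$. Hence the characters whose image has rank $d$ are dense in $\Delta$.

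On a normal projective model of $K$, the map $x\mapsto\operatorname{div}\lambda(x)$ embeds $\Lambda$, and therefore $\Lambda\otimes\R$, in the divisors of degree zero. So every non-zero $x\in\Lambda\otimes\R$ has positive order along some prime divisor. Thus $\chi(x)>0$ for some $\chi\in\Delta$, which we may take of rank $d$. By compactness of the unit sphere, finitely many such characters $\chi_i=\nu_i\circ\lambda$ satisfy (V5).

For a given $i$, choose $t_1,\dots,t_d\in\lambda(\Lambda)$ with rationally independent valuations. Distinct monomials in them have distinct valuations. So they form a transcendence basis, and the residue field of $K_0(t)=K_0(t_1,\dots,t_d)$ is $K_0$. Since $K/K_0(t)$ is finite, the residue field of $\nu_i$ is finite over $K_0$.

Fix a composition series $E=E_1\supset\dots\supset E_{l+1}=0$ and isomorphisms $E_e/E_{e+1}\cong K$. For $m\in E_e\setminus E_{e+1}$ with image $\bar m\in K$, put $v_i(m)=(e,\nu_i(\bar m))$. Properties (V2) and (V3) follow.

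The graded algebra $\bigoplus_{r\in\mathbb N}\Bbbk[B(0,r)]$ is generated in degree one, hence Noetherian, and $\bigoplus_rV(B(0,r))$ is a finitely generated module over it. So its submodules $\bigoplus_r(V(B(0,r))\cap E_e)$ are finitely generated. Consequently there is a finite set $F\subseteq K$ such that, for all $e$ and $r$, the image of $V(B(0,r))\cap E_e$ in $K$ lies in the $K_0$-span $L_r$ of $\lambda(B(0,r))F$.

Fix a basis of $K$ over $K_0(t)$. The matrices of multiplication by elements of $L_r$ have a common denominator in $K_0[t]$ of degree at most $Cr$, and numerators of degree at most $Cr$. This gives $\dim_{K_0}L_r\le Cr^d$ and hence (V1), also when $d=0$. A non-zero polynomial in $t$ has the valuation of one of its monomials. So for $0\ne f\in L_r$, the non-zero coefficients $c_j$ of the characteristic polynomial of $f$ satisfy $|\nu_i(c_j)|\le Cr$. Two non-zero terms of the equation $\sum c_jf^j=0$ have the same valuation, whence $|\nu_i(f)|\le Cr$. Together with (V3), this gives (V4).
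\end{proof}

We write $(v,\chi)$ for any one of the pairs $(v_i,\chi_i)$. The set of \emph{values} of a submodule $W$ is $v(W)\coloneqq v(W\setminus\{0\})$. By (V2), $v(m+m')=\min\{v(m),v(m')\}$ whenever $v(m)\ne v(m')$.

\begin{lem}\label{lem:count}
Let $V,W\subseteq M$ be submodules, with $\dim V<\infty$.
\begin{enumerate}
\item We have $|v(W+V)\setminus v(W)|\le\dim V$. In particular, $|v(V)|\le\dim V$.
\item For every finite $Z\subseteq\Gamma$ there is a submodule $V'\subseteq V$ with $v(V')\cap Z=\varnothing$ and $\dim V/V'\le C|Z|$.
\end{enumerate}
\end{lem}
\begin{proof}
If $v(m)=z\notin v(W)$, then $m\notin W+\{v>z\}$. So each new value gives a jump in the filtration induced on $(W+V)/W$. This proves (1).

For $z\in Z$, embed $(V\cap\{v\ge z\})/(V\cap\{v>z\})$ in $\Bbbk^C$. Since $\Bbbk$ is self-injective, the resulting map on $V\cap\{v\ge z\}$ extends to $V$. Let $V'$ be the intersection of the kernels of these extensions. This proves (2).
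\end{proof}

\section{Background on random walks and Poisson boundaries}\label{sec:background}

\subsection{The Poisson boundary and entropy}
Let $\mu$ be a finitely supported probability measure on a group $G$. The $\mu$-random walk is $w_n=g_1\cdots g_n$, with independent increments of law $\mu$. We denote by $\P$ the law of $w=(w_n)_{n\ge0}$. The Poisson boundary is the space of ergodic components of the time shift, and $\bnd$ denotes the projection onto it. Modulo $\P$-null sets, $\bnd$ generates the tail $\sigma$-algebra \cite{Der80,KV83}.

The group acts on the space of trajectories with arbitrary starting point. A \emph{$\mu$-boundary} corresponds to a $G$-invariant $\sigma$-algebra of shift-invariant events in this space. We use the following form of Kaimanovich's criterion, where $H$ denotes Shannon entropy.

\begin{thm}[{\cite[Theorems 4.5 and 4.6]{Kai00}}]\label{thm:criterion}
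A $\mu$-boundary $\mathcal B$ is the Poisson boundary if and only if $H(w_n\mid\mathcal B)=o(n)$.
\end{thm}

We also use Shannon's theorem \cite{Der80,KV83}: the sequence $-\frac1n\log\mu^{*n}(w_n)$ converges almost surely to $h(\mu)=\lim H(w_n)/n$.

\subsection{Random walks on lattices}
A centered random walk $(S_n)$ on $\Z^D$ satisfies $\sup_x\P(S_n=x)\le Cn^{-D/2}$ \cite[Section 7]{Spi76}. Put
\[
\omega_a(k)\coloneqq\sqrt k/(\log k)^a.
\]
If $D\ge3$, then almost surely
\begin{equation}\label{eq:escape}
\omega_2(k)\le|S_k|\le\sqrt k\log k\qquad\text{for all large }k.
\end{equation}
The upper bound follows from Hoeffding's inequality. For the lower bound, note that the expected time spent in $B(0,2r)$ after time $n$ is at most $Cr^3/\sqrt n$. A visit to $B(0,r)$ is followed on average by at least $cr^2$ steps in $B(0,2r)$. So such a visit after time $n$ has probability at most $Cr/\sqrt n$. Now apply the Borel--Cantelli lemma with $r=\omega_2(2n)$ and $n$ \emph{dyadic}, that is, a power of $2$.

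\section{Random walks on primary groups}\label{sec:walks}

In this section $G$ is primary of degree $d\ge3$ and $\mu$ is centered. We define $M_0$ using the generating set $\supp\mu$. Write $w_n=(m_n,q_n)$ and $S_n=\bar q_n\in\Lambda$, and let $b\ge1$ be an integer that bounds the steps of $(S_n)$. The \emph{trace} is $T=\{S_n:n\ge0\}$. Since
\[
m_{n+1}-m_n\in V(\{S_n\})\qquad\text{and}\qquad|S_n|\to\infty,
\]
the sequence $(m_n)$ is eventually constant modulo $V(T\setminus B(0,R))$ for each $R$. It therefore defines a point $\Lim(w)\in\partial G$ over the track of $T$. The map $\Lim$ is defined for any starting point, and it is equivariant and shift-invariant.

We mark with a prime the objects attached to a second trajectory $w'$. By definition, $\Lim(w)=\Lim(w')$ if and only if $T$ and $T'$ are parallel and there is a set $U$ parallel to $T$ such that
\begin{equation}\label{eq:samelimit}
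\text{for every }R,\qquad m_n-m_n'\in V\big(U\setminus B(0,R)\big)\quad\text{for all large }n.
\end{equation}
One can take $U=\{x:\dist(x,T)\le C(1+|x|)^\theta\}$ with $C$ and $\theta$ rational, so this relation is Borel.

We will work with the submodules spanned by \emph{wide tubes} and \emph{thin tubes},
\[
X_n^a\coloneqq V\Big(\bigcup_{k\ge n}B(S_k,\omega_a(k))\Big),\qquad
N_L[n_1,n_2)\coloneqq V\Big(\bigcup_{n_1\le k<n_2}B(S_k,L)\Big),
\]
where $n$ is large and $L\ge1$. By \eqref{eq:escape}, for every $U$ parallel to $T$ and all $a$ and $n$,
\begin{equation}\label{eq:absorb}
V\big(U\setminus B(0,R)\big)\subseteq X_n^a\qquad\text{for all large }R.
\end{equation}

\subsection{The values of a tube}
Cancellation can give a sum of submodules values that are far from the values of the summands. The next lemma shows that these values are nevertheless unlikely to fall at a given place. Say that a random submodule $V$ is \emph{anchored at time $a$} if $q_a^{-1}V$ is a function of $g_{a+1},g_{a+2},\dots$. It is then anchored at all earlier times too.

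\begin{lem}\label{lem:exposure}
Let $1\le a_1\le\dots\le a_J$. Let $V_j$ be anchored at time $a_j$, and let $X$ be anchored at time $a_J$. Then for every $z\in\Gamma$,
\[
\P\Big(z\in v\big(X+\textstyle\sum_jV_j\big)\setminus v(X)\Big)\le C\displaystyle\sum_ja_j^{-d/2}\,\E\dim V_j.
\]
\end{lem}
\begin{proof}
We add the submodules in reverse order. Put $W_j=X+V_j+\dots+V_J$ and $W_{J+1}=X$, and let $Z_j=v(W_j)\setminus v(W_{j+1})$. By Lemma \ref{lem:count}, $|Z_j|\le\dim V_j$. By (V3), the set $Z_j-\chi(S_{a_j})$ is independent of $S_{a_j}$. Since $\chi(S_n)$ is a centered random walk on a group isomorphic to $\Z^d$, we get $\P(z\in Z_j)\le Ca_j^{-d/2}\,\E|Z_j|$. Sum over $j$.
\end{proof}

\begin{cor}\label{cor:tubes}
The following hold for every $z\in\Gamma$.
\begin{enumerate}
\item If $0\le a\le n/2$, then $\P\big(z\in v(q_a^{-1}X_n^4)\big)\le C(\log n)^{-3}$.
\item Let $\gamma\ge1$, $a+\gamma\le n$ and $W=X_n^5+N_L[a+\gamma,n)$. Then
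\[
\P\big(z\in v(q_a^{-1}W)\setminus v(q_a^{-1}X_n^5)\big)\le CL^d\gamma^{-1/2}.
\]
\end{enumerate}
\end{cor}
\begin{proof}
We apply Lemma \ref{lem:exposure} to the walk restarted at time $a$.

For (1), put $\rho=\omega_4(2^{i+1}n)$ and cut $[2^in,2^{i+1}n)$ into at most $C\log^8(2^in)$ intervals of length at most $\rho^2$. The part of the tube over one interval spans a submodule anchored at the start of that interval. The maximal displacement during the interval has $d$-th moment at most $C\rho^d$, so by (V1) this submodule has expected dimension at most $C\rho^d$. The $i$-th scale thus contributes at most $C\log^{8-4d}(2^in)\le C\log^{-4}(2^in)$. Sum over finitely many $i$, with $X=0$, and pass to the increasing limit.

For (2), use the submodules $V(B(S_k,L))$ and the bound $\sum_{k\ge\gamma}k^{-d/2}\le C\gamma^{-1/2}$.
\end{proof}

\begin{lem}\label{lem:empty}
Almost surely, $v(X_n^5)$ and $v\big(V(B(0,\omega_5(n)))\big)$ are disjoint for all large $n$.
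\end{lem}
\begin{proof}
By monotonicity it suffices to prove this for dyadic $n$, with the radius $r=2\omega_5(n)$. Suppose that $z$ is a common value. Then all the points $z+\chi(x)$, $x\in B(0,r)$, are common values of $X_n^4$ and $V(B(0,2r))$. There are at least $cr^d$ such points. By (V1) and Corollary \ref{cor:tubes}(1), the expected number of common values of these two submodules is at most $Cr^d(\log n)^{-3}$. So the event has probability at most $C(\log n)^{-3}$, which is summable over dyadic $n$.
\end{proof}

\begin{rem}
By Lemma \ref{lem:empty} and \eqref{eq:absorb}, the module $M$ almost surely embeds in its completion along the track of $T$. In particular, $[G,G]$ acts freely on almost all limits.
\end{rem}

\subsection{The span of a tube is concentrated near the tube}
Fix $\delta\coloneqq1/(400d)$.

\begin{lem}\label{lem:local}
Almost surely, the following holds for all large dyadic $n$. Let $L=n^{4\delta}$ and $W=X_n^5+N_L[0,n)$. If $|x|\le\omega_{12}(n)$ and $\dist(x,T)\ge n^{1/2-\delta/4}$, then
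\[
\dim\Big(W\cap V\big(B(x,n^{1/2-\delta/3})\big)\Big)\le n^{0.95}.
\]
\end{lem}
\begin{proof}
Put $\ell=\lfloor n^{3/10}\rfloor$ and $\gamma=\lfloor n^{1/5}\rfloor$. Let $n'=J\ell$ be the largest multiple of $\ell$ below $n/\log^{13}n$. We cut $[0,n')$ into blocks of length $\ell$, each ending with a gap of length $\gamma$. Define
\[
a_j=(j+1)\ell-\gamma,\qquad V_j=N_L[j\ell,a_j),\qquad W_j=X_n^5+N_L[j\ell,n).
\]

\emph{Step 1: removing cancellations.} For $0\le j<J$ let
\[
Z_{ij}=v_i(V_j)\cap\big(v_i(W_{j+1})\setminus v_i(X_n^5)\big).
\]
The set $v_i(V_j)$ has at most $C\ell L^d$ elements and is known at time $a_j$. By Corollary \ref{cor:tubes}(2),
\[
\E\sum_{i,j}|Z_{ij}|\le CnL^{2d}\gamma^{-1/2}\le Cn^{0.92}.
\]
So almost surely $\sum_{i,j}|Z_{ij}|\le n^{0.94}$ for all large dyadic $n$. By \eqref{eq:escape}, for large $n$ all the $V_j$ lie in $V(B(0,\omega_5(n)))$. Lemma \ref{lem:empty} then gives $Z_{ij}=v_i(V_j)\cap v_i(W_{j+1})$.

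By Lemma \ref{lem:count}(2) there are submodules $V_j'\subseteq V_j$, of codimension at most $C\sum_i|Z_{ij}|$, such that
\begin{equation}\label{eq:nocancel}
v_i(V_j')\cap v_i(W_{j+1})=\varnothing\qquad\text{for all }i,j.
\end{equation}
The parts of the thin tube over the gaps have total dimension at most $CJ\gamma L^d\le Cn^{0.91}$. Hence $W'\coloneqq\sum_{j<J}V_j'+W_J$ has codimension at most $n^{0.95}$ in $W$. It remains to show that $W'\cap V(B(x,\rho))=0$, where $\rho=n^{1/2-\delta/3}$.

\emph{Step 2: locating an element of $W'$.} Suppose that $f=f_0+\dots+f_{J-1}+y$ is a non-zero element of $V(B(x,\rho))$, with $f_j\in V_j'$ and $y\in W_J$. Applying \eqref{eq:nocancel} for $j=0,1,\dots$ in turn gives
\begin{equation}\label{eq:min}
v_i(f)=\min\{v_i(f_0),\dots,v_i(f_{J-1}),v_i(y)\}\qquad\text{for every }i.
\end{equation}
We have $y\in X_{n'}^5$ and $B(x,\rho)\subseteq B(0,\omega_5(n'))$. So $v_1(f)\ne v_1(y)$ by Lemma \ref{lem:empty}, and $v_1(f)=v_1(f_j)$ for some $j$. In particular $e(f)=e(f_j)$. Now \eqref{eq:min} gives $\nu_i(f)\le\nu_i(f_j)$ for \emph{every} $i$.

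Since $f_j\in V(B(S_{j\ell},\rho))$, property (V4) gives $\chi_i(x-S_{j\ell})\le C\rho$ for every $i$. By (V5), $|x-S_{j\ell}|\le C\rho$. For large $n$ this contradicts the assumption on $\dist(x,T)$.
\end{proof}

\subsection{Submodules that contain the position of the walk}
Put $\hat n\coloneqq\lceil n\log^8n\rceil$ and $s\coloneqq\lfloor n^{2\delta}\rfloor$. A \emph{coarse path at scale $n$} is a sequence $\mathbf y=(y_j)_{0\le j\le\hat n/s}$ in $\Lambda$ with $y_0=0$ and $|y_{j+1}-y_j|\le bs$. There are at most $\exp(n^{1-2\delta+o(1)})$ of them. Define
\[
W_{\mathbf y}\coloneqq X_n^{15}+V\Big(\bigcup_jB(y_j,bs)\Big).
\]

\begin{lem}\label{lem:switch}
Almost surely, for all large $n$, all $k\le n/2$ and all coarse paths $\mathbf y$ at scale $n$,
\[
m_n\in W_{\mathbf y}\quad\Longrightarrow\quad\dim\Big(W_{\mathbf y}\cap V\big(B(S_k,n^{1/2-\delta/2}\log n)\big)\Big)>n^{0.95}.
\]
\end{lem}
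\begin{proof}
Choose non-commuting $g,g'\in\supp\mu$. The products $gg'$ and $g'g$ have the same image in $Q$, and their first coordinates differ by some $f\ne0$.

Fix $n$ and $k$. Put $t=n^{1-\delta}$ and $B=B(S_k,\sqrt t\log n)$. Call $j\in\{k,k+2,k+4,\dots\}$ a \emph{switch} if $j+2\le k+t$ and $\{g_{j+1},g_{j+2}\}=\{g,g'\}$. Let $\mathcal G$ be the $\sigma$-algebra that records all increments, except for the order of $g$ and $g'$ at the switches. The ball $B$, the submodules $W_{\mathbf y}$, and the elements $q_j$ at the switches are $\mathcal G$-measurable. Given $\mathcal G$, we have
\[
m_n=\text{constant}+\sum_{j\text{ switch}}\varepsilon_j\,q_jf,
\]
where the $\varepsilon_j$ are independent and uniform in $\{0,1\}$.

The following hold outside an event whose probability decays faster than any power of $n$, uniformly in $k$. There are at least $ct$ switches. By Hoeffding's inequality, $q_jf\in V(B)$ for each of them. By transience, $\chi(S_j)$ takes no value more than $\log^2n$ times before time $n$. We may therefore restrict to the $\mathcal G$-measurable event that there are at least $t/\log^3n$ switches whose elements $q_jf$ lie in $V(B)$ and have distinct values.

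Suppose that $\dim(W_{\mathbf y}\cap V(B))\le n^{0.95}$. From these switches discard those with $v(q_jf)\in v(W_{\mathbf y}\cap V(B))$. At least $u\coloneqq t/(2\log^3n)$ remain. A non-empty signed sum of the remaining $q_jf$ lies in $V(B)$ and has the value of one of its terms, so it is not in $W_{\mathbf y}$. Hence, once the other $\varepsilon_j$ are fixed, at most one choice of the remaining ones gives $m_n\in W_{\mathbf y}$. Thus $\P(m_n\in W_{\mathbf y}\mid\mathcal G)\le2^{-u}$. This bound is summable over $\mathbf y$, $k$ and $n$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We keep the assumptions of Section \ref{sec:walks} until Subsection \ref{sub:general}. The idea of the proof is as follows. If $w$ and $w'$ have the same limit, then $m_n$ lies in the span of a tube around $w'$. By Lemma \ref{lem:switch}, this span has a large intersection with the span of a ball around $S_k$. By Lemma \ref{lem:local}, applied to $w'$, the point $S_k$ must then be close to $T'$. So closeness of the traces passes from each scale to the smaller ones, and becomes uniform. This lets us attach to each limit a reference trajectory, from which $w_n$ can be recovered with $o(n)$ additional information.

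\subsection{Trajectories with the same limit}
Let $\Omega_j$ be the Borel set of trajectories from the identity that satisfy \eqref{eq:escape} for all $k\ge j$, and the conclusions of Lemmas \ref{lem:local} and \ref{lem:switch} for all dyadic $n\ge j$. These sets increase to a set of full measure. Put $\beta\coloneqq1/2-\delta/5$.

For two trajectories $w,w'$, consider the condition
\[
\mathrm H(n):\qquad\dist(S_k,T')\le\omega_{20}(k)\ \text{ and }\ \dist(S_k',T)\le\omega_{20}(k)\quad\text{for all }k\ge n.
\]
Suppose that both trajectories satisfy \eqref{eq:escape} for $k\ge j$. Comparing norms shows that, for $k$ large in terms of $j$,
\begin{equation}\label{eq:times}
|S_k-S_{k'}'|\le\omega_{20}(k)\quad\Longrightarrow\quad k/\log^7k\le k'\le k\log^7k.
\end{equation}
For such $k'$ and $a\le20$ we have $\omega_a(k)+\omega_{20}(k)\le\omega_{a-5}(k')$. Therefore, for $n$ large in terms of $j$, condition $\mathrm H(n)$ implies
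\begin{equation}\label{eq:compare}
X_n^a(w)\subseteq X_{n/\log^7n}^{a-5}(w')\quad(a=10,15),\qquad V(\{S_k':k\ge\hat n\})\subseteq X_n^{15}(w),
\end{equation}
and the same with $w$ and $w'$ exchanged.

\begin{prop}\label{prop:rigidity}
For every $j$ there is $n_j$ such that any $w,w'\in\Omega_j$ with $\Lim(w)=\Lim(w')$ satisfy
\begin{enumerate}
\item[(a)] $\dist(S_k,T')\le k^\beta$ and $\dist(S_k',T)\le k^\beta$ for all $k\ge n_j$;
\item[(b)] $m_n-m_{\hat n}'\in X_n^{15}(w)$ for all $n\ge n_j$.
\end{enumerate}
\end{prop}
\begin{proof}
In this proof, ``large'' means large in terms of $j$ only.

First, $\mathrm H(n)$ implies the inclusion in (b) when $n$ is large. Indeed, write
\begin{equation}\label{eq:three}
m_n-m_{\hat n}'=(m_n-m_i)+(m_i-m_i')+(m_i'-m_{\hat n}'),
\end{equation}
and let $i\to\infty$. The first term lies in $X_n^{15}(w)$. The second one eventually does by \eqref{eq:samelimit} and \eqref{eq:absorb}, and the third one does by \eqref{eq:compare}.

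Next, let $k$ be large and let $n$ be the dyadic integer in $[k\log^{40}k,\,2k\log^{40}k)$. We claim that $\mathrm H(n)$ implies the inequalities in (a) for this $k$. Let $\mathbf y$ be the coarse path $y_i=S_{is}'$ at scale $n$. The balls $B(y_i,bs)$ cover $S_0',\dots,S_{\hat n}'$, so their span contains $m_{\hat n}'$. By the previous paragraph, $m_n\in W_{\mathbf y}(w)$. Lemma \ref{lem:switch} for $w$ gives
\begin{equation}\label{eq:big}
\dim\Big(W_{\mathbf y}(w)\cap V\big(B(S_k,n^{1/2-\delta/2}\log n)\big)\Big)>n^{0.95}.
\end{equation}
Let $n_*$ be the largest dyadic integer below $n/\log^7n$, and let $L=n_*^{4\delta}\ge bs$. By \eqref{eq:compare},
\[
W_{\mathbf y}(w)\subseteq X_{n_*}^5(w')+N_L[0,n_*)(w').
\]
Moreover, $|S_k|\le\omega_{12}(n_*)$ and $n^{1/2-\delta/2}\log n\le n_*^{1/2-\delta/3}$. So \eqref{eq:big} and Lemma \ref{lem:local}, applied to $w'$ at scale $n_*$, force
\[
\dist(S_k,T')<n_*^{1/2-\delta/4}\le k^\beta.
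\]
The claim follows by symmetry.

Since $n>k$ and $k^\beta\le\omega_{20}(k)$, the claim shows that $\mathrm H(k+1)$ implies $\mathrm H(k)$ for all large $k$. The traces are parallel, so by \eqref{eq:escape} condition $\mathrm H(k)$ holds for some $k$, which may depend on the pair. By downward induction it holds for all large $k$. This gives (a) and (b).
\end{proof}

We take $n_j$ large enough that \eqref{eq:times} holds from $n_j$ on, and that (a) and \eqref{eq:escape} imply \eqref{eq:compare} for $n\ge n_j$. By \eqref{eq:times}, each instance of (a) or (b) involves only a bounded number of steps of $w'$.

\subsection{The limit determines the boundary point}
The following lemma bounds the information lost by reducing modulo a submodule that has few values at prescribed places.

\begin{lem}\label{lem:digits}
Let $\zeta$ be a random element of $M$, each of whose possible values has probability at least $e^{-h}$. Let $Y$ be a random submodule such that $Y$ and $\zeta+Y$ are measurable with respect to a $\sigma$-algebra $\mathcal F$. Let $W$ be a random submodule independent of $\zeta$. Then
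\[
H(\zeta\mid\mathcal F)\le h\Big(\sup_z\P\big(z\in v(W)\big)+\P(Y\not\subseteq W)\Big).
\]
\end{lem}
\begin{proof}
Let $z_1<\dots<z_r$ be the images under $v$ of the non-zero differences of elements in the support of $\zeta$. Let $\alpha_i$ be the class of $\zeta$ modulo $\{v>z_i\}$, and let $\alpha_0$ be constant. Then $\alpha_r$ determines $\zeta$. The random variables $\iota_i=-\log\P(\alpha_i\mid\alpha_{i-1})$ are non-negative functions of $\zeta$, and their sum is at most $h$.

If $z_i\notin v(Y)$, then $\alpha_{i-1}$ and $\zeta+Y$ determine $\alpha_i$. Indeed, the difference of two candidates lies in $Y\cap\{v\ge z_i\}\subseteq\{v>z_i\}$. On the event $\{z_i\in v(Y)\}\in\mathcal F$, we apply Gibbs' inequality with the reference distribution $\P(\,\cdot\mid\alpha_{i-1})$. This gives
\[
H(\alpha_i\mid\alpha_{i-1},\mathcal F)\le\E\big[\iota_i\mathbf 1_{z_i\in v(Y)}\big]\le\E[\iota_i]\,\P\big(z_i\in v(W)\big)+\E\big[\iota_i\mathbf 1_{Y\not\subseteq W}\big].
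\]
Sum over $i$.
\end{proof}

\begin{prop}\label{prop:maximal}
On a set of full measure, $\Lim(w)=\Lim(w')$ implies $\bnd(w)=\bnd(w')$.
\end{prop}
\begin{proof}
The measurable unions of fibers of $\Lim$ form a $\mu$-boundary $\mathcal B$. We will show that $H(w_n\mid\mathcal B)=o(n)$. By Theorem \ref{thm:criterion}, every shift-invariant event then agrees almost surely with a union of fibers. Applying this to a countable family that separates the points of the Poisson boundary proves the proposition.

\emph{Step 1: the reference trajectory.} For $w\in\bigcup_j\Omega_j$, take the least $j$ for which the set
\[
\{w'\in\Omega_j:\Lim(w')=\Lim(w)\}
\]
is non-empty. Let $\sigma(w)$ be the lexicographically least element of its closure in the compact space $(\supp\mu)^{\mathbb N}$ of increments. The map $\sigma$ is $\mathcal B$-measurable, because the event that the displayed set meets a given cylinder is analytic and is a union of fibers.

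If $w\in\Omega_j$, then $\sigma(w)$ satisfies \eqref{eq:escape} for $k\ge j$, and the pair $(w,\sigma(w))$ satisfies (a) and (b). Indeed, for fixed $w$, these conditions together define a closed set of second trajectories. From now on $w'=\sigma(w)$. Let $A_n$ be the event that $w\in\Omega_j$ for some $j$ with $n_j\le n$. Then $\P(A_n)\to1$.

\emph{Step 2: additional information.} Let $s=\lfloor n^{2\delta}\rfloor$ and $\gamma=\lfloor n^{1/5}\rfloor$, and let $\ell$ be the largest multiple of $s$ below $n^{3/10}$. Put $n^+=\lceil n\log^{20}n\rceil$, and $a_j=(j+1)\ell-\gamma$ for $0\le j<\lfloor n/\ell\rfloor$. Let $\mathcal D$ record
\begin{itemize}
\item the positions $S_{is}$ with $is\le n^+$;
\item the elements $q_{a_j}$, and the increments between times $a_j$ and $(j+1)\ell$;
\item whether $A_n$ occurs.
\end{itemize}
Then
\[
H(\mathcal D)\le C\frac{n^+}{s}\log n+C\frac n\ell(\log n+\gamma)=o(n).
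\]
Let $\zeta_j=q_{a_j}^{-1}(m_{a_j}-m_{j\ell})$, which is a function of the increments between times $j\ell$ and $a_j$. Let $\mathcal F_j$ be generated by $w'$, $\mathcal D$ and $w_{j\ell}$. Since $\mathcal F_j$ and $\zeta_j$ determine $w_{(j+1)\ell}$, we have
\begin{equation}\label{eq:chain}
H(w_n\mid\mathcal B)\le o(n)+\sum_jH(\zeta_j\mid\mathcal F_j).
\end{equation}

\emph{Step 3: recovering one block.} Consider the $\mathcal F_j$-measurable submodule
\[
Y_j=X_{n\log^{10}n}^{10}(w')+V\Big(\bigcup_{(j+1)\ell\le is\le n^+}B(S_{is},bs)\Big).
\]
On $A_n$, it contains $X_{n^+}^{15}(w)$ by \eqref{eq:compare}. So (b) gives
\[
m_{(j+1)\ell}\equiv m_{n^+}\equiv m'_{\widehat{n^+}}\pmod{Y_j}.
\]
Hence, on $A_n$, the $\sigma$-algebra $\mathcal F_j$ determines $\zeta_j$ modulo $q_{a_j}^{-1}Y_j$. Again by \eqref{eq:compare}, on $A_n$ we have
\[
Y_j\subseteq W_j\coloneqq X_{2n}^5(w)+N_{bs}[(j+1)\ell,2n)(w).
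\]
The submodule $W_j$ is anchored at time $a_j$, so $q_{a_j}^{-1}W_j$ is independent of $\zeta_j$.

Apply Lemma \ref{lem:digits} with $h=C\ell$ and $W=q_{a_j}^{-1}W_j$, taking $Y=q_{a_j}^{-1}Y_j$ on $A_n$ and $Y=M$ elsewhere. By Corollary \ref{cor:tubes},
\[
H(\zeta_j\mid\mathcal F_j)\le C\ell\Big((\log n)^{-3}+s^d\gamma^{-1/2}+1-\P(A_n)\Big)=o(\ell),
\]
uniformly in $j$. So the right-hand side of \eqref{eq:chain} is $o(n)$.
\end{proof}

\subsection{The boundary point determines the limit}
Shift-invariance of $\Lim$ does not give this direction by itself, because $\partial G$ is not given as a standard Borel space.

\begin{prop}\label{prop:converse}
On a set of full measure, $\bnd(w)=\bnd(w')$ implies $\Lim(w)=\Lim(w')$.
\end{prop}
\begin{proof}
Fix $\beta<\beta'<1/2$, and put $U_n=\bigcup_{k\ge n}B(S_k,k^{\beta'})$. After enlarging $n_j$, condition (a) and \eqref{eq:times} imply that $S_k'\in U_n$ for $n\ge n_j$ and $k\ge\hat n$. Let $F_j$ be the set of pairs in $\Omega_j\times\Omega_j$ that satisfy (a) and
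\[
m_n-m_{\hat n}'\in V(U_n)\qquad\text{for all }n\ge n_j.
\]

The two members of a pair in $F_j$ have the same limit. Indeed, $T$, $T'$ and $U_0$ are parallel by (a) and \eqref{eq:escape}. By \eqref{eq:three}, $m_i-m_i'\in V(U_n)$ for $i\ge\hat n$, and $U_n$ avoids any given ball when $n$ is large.

On the other hand, $F_j$ contains every pair in $\Omega_j\times\Omega_j$ whose members eventually coincide. This follows from Proposition \ref{prop:rigidity}(a) and \eqref{eq:three}, whose middle term then vanishes.

Let $\pi_i$ be the law of two trajectories of law $\P$ that coincide from time $i$ on and are conditionally independent given this common part. Then
\[
\pi_i(F_j)\ge2\P(\Omega_j)-1.
\]
Let $\pi=\int\P^\xi\otimes\P^\xi\,d(\bnd_*\P)(\xi)$, where $\P^\xi$ is the conditional law given $\bnd=\xi$. By reverse martingale convergence, $\pi_i\to\pi$ on every finite union of measurable rectangles. Each of the countably many conditions that define $F_j$ inside $\Omega_j\times\Omega_j$ involves a bounded number of steps of $w'$. So $F_j$ is a decreasing intersection of such unions, and $\pi(F_j)\ge2\P(\Omega_j)-1$.

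Letting $j\to\infty$, we find that for almost every $w$, the fiber of $\Lim$ through $w$ has full $\P^{\bnd(w)}$-measure. If two such trajectories have the same boundary point, then their fibers intersect and hence coincide.
\end{proof}

\subsection{The general case}\label{sub:general}
Propositions \ref{prop:maximal} and \ref{prop:converse} identify the Poisson boundary of a primary group $G$ of degree at least $3$ with $\partial G$. The remaining primary quotients are handled by the cautiousness argument of Erschler and Frisch \cite{EF}, which we include for completeness.

\begin{lem}\label{lem:liouville}
Let $G$ be primary, of positive characteristic and degree $d\le2$, or of characteristic $0$ and degree $d\le1$. Then $h(\mu)=0$ for every centered $\mu$.
\end{lem}
\begin{proof}
Suppose that $q_0,\dots,q_n$ all have word length at most $R=\varepsilon\sqrt n$. We count the possible values of $m_n$. In positive characteristic there are at most $\exp(CR^2)$, by (V1).

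In characteristic $0$, the module $E$ is a finite-dimensional vector space over $\mathbb Q$ if $d=0$. If $d=1$, it is one over $\mathbb Q(t)$, for some $t\in Q$ with $\lambda(t)$ transcendental. The group $Q$ acts by matrices. After multiplication by a common denominator, the coordinates of $m_n$ are integer polynomials of degree at most $CR$, with coefficients bounded by $ne^{CR}$.

In both cases $w_n$ lies in a fixed set of size at most $\exp(C\varepsilon^2n+o(n))$. By Donsker's theorem, this happens with probability bounded below as $n\to\infty$. Shannon's theorem gives $h(\mu)\le C\varepsilon^2$ for every $\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $w_n^\p$ be the image of $w_n$ in $G_\p$, and let $\mathcal B_\p$ be the Poisson boundary of this centered walk. The join $\mathcal B$ of the $\mathcal B_\p$ is a $\mu$-boundary of $G$. Since $G$ embeds in $\prod_\p G_\p$,
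\[
H(w_n\mid\mathcal B)\le\sum_\p H(w_n^\p\mid\mathcal B_\p)=o(n).
\]
So $\mathcal B$ is the Poisson boundary. If $d_\p\le2$, then $\mathcal B_\p$ is trivial, by our hypothesis and Lemmas \ref{lem:primary} and \ref{lem:liouville}; nilpotent groups have polynomial growth and hence zero entropy. If $d_\p\ge3$, then $\mathcal B_\p$ is $\partial_\p G$ by Propositions \ref{prop:maximal} and \ref{prop:converse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:baumslag}]
Here $\Lambda=\Z^{2d}$, and we may compute the completions with $M_0=\F_p$. So $V(A)$ is the span of $\lambda(A)$.

We first check that $\supp\varphi$ is almost surely parallel to $T$. It lies in a bounded neighborhood of $T$. For the converse, consider switches of the lamplighter walk between times $k$ and $k+k^{1/4}$, as in Lemma \ref{lem:switch}. Except on events of summable probabilities, they occur at $k^{1/5}$ or more distinct positions. Distinct translates of a non-zero finitely supported configuration are linearly independent. So the conditional probability that $\varphi$ vanishes on $B(S_k,Ck^{1/4})$ is at most $2^{-k^{1/5}}$. The Borel--Cantelli lemma and \eqref{eq:escape} prove the assertion.

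Now let $T$ and $T'$ be parallel. In both \eqref{eq:samelimit} and condition (2) of the theorem, we may enlarge $U$ so that it contains the supports of all the lamp configurations $\varphi_n$ and $\varphi_n'$. Then $m_n-m_n'\in V(U\setminus B(0,R))$ if and only if some relation supported in $U$ agrees with $\varphi_n-\varphi_n'$ on $B(0,R)$. For large $n$, the latter configuration agrees with $\varphi-\varphi'$ on this ball. So conditions (1) and (2) say exactly that the limits in $\partial\mathsf B_d(p)$ are equal. Propositions \ref{prop:maximal} and \ref{prop:converse} finish the proof.
\end{proof}

\section{Absence of stabilizing coordinates}\label{sec:nolamps}

We end by showing that the boundary of a Baumslag group cannot in general be described by limits of linear coordinates.

\begin{prop}\label{prop:nolamps}
Let $p$ be a sufficiently large prime. Let $(m_n,S_n)$ be the simple random walk on $\mathsf B_3(p)=M\rtimes\Z^6$ with generators $(\pm1,0)$ and $(0,\pm e_i)$. For every non-zero homomorphism $f:M\to\F_p$, the sequence $f(m_n)$ almost surely changes infinitely often.
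\end{prop}
\begin{proof}
It suffices to show that $(S_n)$ almost surely visits the non-empty set $A=\{x:f(\lambda(x))\ne0\}$ infinitely often, since each visit is followed by a change with a fixed positive probability.

\emph{Step 1: a count in the plane.} Suppose that $F:\Z^2\to\F_p$ satisfies
\[
F(a,r+1)=F(a,r)+F(a+1,r),\qquad F(0,0)\ne0.
\]
Put $h=\lfloor\sqrt p/2\rfloor$. We claim that $F$ has at least $ph/2$ non-zero entries in $[-2p,2p]^2$.

For $0\le r\le p$, row $-r$ has a non-zero entry with $0\le a\le r$. Suppose that this row has fewer than $h$ non-zero entries in $[-2p,2p]$. Then that entry belongs to a block of length at most $h^2$ with $h$ zeros on each side. Let $P(X)=\sum F(a,-r)X^a$, summed over the block. The coefficients of $(1+X^{-1})^hP(X)$ appear in row $-r+h$. This Laurent polynomial vanishes to order at least $h$ at $-1$, and its exponents are distinct modulo $p$. A Vandermonde determinant shows that it has more than $h$ terms. So one of the rows $-r$ and $-r+h$ always has at least $h$ non-zero entries in $[-2p,2p]$, which proves the claim.

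\emph{Step 2: a spread-out measure on $A$.} Let $x\in A$ and $j\ge0$. The function $y\mapsto f(\lambda(x+p^jy))$ satisfies the above recurrence in each of the three pairs of coordinates. Applying the claim three times gives at least $(ph/2)^3$ vectors $y\in B(0,2p)$ with $x+p^jy\in A$.

Start from a fixed point $x_k=x\in A$. For $j=k-1,\dots,0$, put $x_j=x_{j+1}+p^jy_j$, where $y_j\in B(0,2p)$ is uniform among the choices with $x_j\in A$. Let $\eta$ be the law of $x_0$. If $x_0\in B(z,p^j)$, then $x_i\in B(z,5p^i)$ for $j\le i<k$, which leaves at most $11^6$ choices for each $y_i$. For large $p$ we have $11^6(ph/2)^{-3}\le p^{-17/4}$. Therefore
\[
\eta\big(B(z,p^j)\big)\le p^{-17(k-j)/4}\qquad(z\in\Z^6,\ 0\le j\le k).
\]

\emph{Step 3: recurrence.} The Green function of $(S_n)$ is comparable to $(1+|z|)^{-4}$. Summing over $j$, we see that the Green potential of $\eta$ is everywhere at most $Cp^{-4k}$.

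Fix $R$, and let $\eta'$ be the restriction of $\eta$ to $A\setminus B(0,R)$. For large $k$ it has mass at least $1/2$ and is supported in $B(0,5p^k)$. So its potential at the origin is at least $cp^{-4k}$. By the strong Markov property, the walk hits $A\setminus B(0,R)$ with probability at least $c/C$, independently of $R$. Hence it visits $A$ infinitely often with positive probability. By the Hewitt--Savage law, it does so almost surely.
\end{proof}

\end{document}
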